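# Weyl's Law for Random Belyi Surfaces with a Polylogarithmic Remainder

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, with high probability, the number of Laplace eigenvalues below a given energy on a Brooks–Makover random surface built from $n$ triangles matches the Plancherel prediction up to an error $(\log n)^{C}$. This is optimal up to the logarithmic factor, and it gives a local Weyl law in windows holding only polylogarithmically many eigenvalues. The main ingredient is a rigidity theorem for the index of a quadratic form assembled along a random cubic graph. That theorem makes no assumption on the limiting spectrum, and its error is polynomial in the number of variables per edge.

## 1 Introduction

The Brooks–Makover model [BM04] is one of the three standard models of random closed hyperbolic surfaces. Take an even number $n$ of oriented ideal hyperbolic triangles and a uniformly random perfect matching $M$ of their $N=3n$ sides, which we call *half-edges*. Gluing matched sides without shear, respecting orientations, gives a cusped surface $S^O$ of area $\pi n$. Its conformal compactification $S^C$ is the *random Belyi surface*. With high probability $S^C$ is connected of genus $(1+o(1))n/4$, and we equip it with its hyperbolic metric.

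Let $\mathcal N^C(\lambda)$ be the number of eigenvalues of the Laplacian $\Delta\ge0$ of $S^C$ in $[0,\lambda]$. With $T=\sqrt{(\lambda-1/4)_+}$ and $\varphi$ the scattering determinant, the counting function of $S^O$ is
$$\mathcal N^O(\lambda)=\#\{L^2\text{-eigenvalues}\le\lambda\}-\frac1{4\pi}\int_{-T}^{T}\frac{\varphi'}{\varphi}\Big(\frac12+it\Big)\,dt .$$
Both surfaces look like $\mathbb H^2$ near most points. The expected main term is therefore $n\mu(\lambda)$, where
$$\mu(\lambda)=\frac12\int_0^{T}t\tanh(\pi t)\,dt$$
is the Plancherel measure per triangle.

**Problem 1.1 (Weyl remainder).** For fixed $\lambda$, how large is $\mathcal N^C(\lambda)-n\mu(\lambda)$ as $n\to\infty$?

Independent eigenvalues would give a remainder of order $\sqrt n$. Spectra of random surfaces are instead expected to follow random matrix statistics, which predict a remainder $n^{o(1)}$. The best bounds we know of, proved for other models of random surfaces, have the form $n^{1-\alpha}$ with $\alpha$ small.

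### 1.1 Main Results

We confirm the random matrix prediction for the exponent.

**Theorem 1.2 (Weyl law).** There is an absolute constant $C$ such that for every $\Lambda>0$ and $\mathcal N\in\{\mathcal N^C,\mathcal N^O\}$,
$$\sup_{0\le\lambda\le\Lambda}\Pr\big[\,|\mathcal N(\lambda)-n\mu(\lambda)|>(\log n)^C\,\big]\longrightarrow0\qquad(n\to\infty).$$

The mean level spacing has order $1/n$. Applying the theorem at both ends of an interval resolves the spectrum almost down to this scale.

**Corollary 1.3 (Local Weyl law).** Fix $\lambda>1/4$, and let $\eta\le1$ satisfy $n\eta/(\log n)^C\to\infty$. With high probability $S^C$ has $(1+o(1))\,n(\mu(\lambda+\eta)-\mu(\lambda))$ eigenvalues in $(\lambda,\lambda+\eta]$.

Our main technical result concerns matrices. A *cell* is a real quadratic form $A$ on $(\mathbb R^k)^3\oplus\mathbb R^{k'}$ that is invariant under $\mathbb Z/3$, acting cyclically on the first summand and orthogonally on the second. Place a copy of $A$ on each triangle, so that each half-edge $x$ carries a variable $f_x\in\mathbb R^k$. Let $H_M$ be the sum of these copies, restricted to the subspace where $f_x=-f_y$ for all $xy\in M$.

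The same construction on the cubic tree gives an operator $H_\infty$. Let $\nu(A)$ be the von Neumann dimension per vertex of its negative spectral subspace. We write $\operatorname{ind}$ for the number of strictly negative eigenvalues.

**Theorem 1.4 (Index rigidity).** There is an absolute constant $C$ such that for every cell $A$ and every $L\ge2k\log n$,
$$\Pr\big[\,|\operatorname{ind}H_M-n\nu(A)|>L^C\,\big]\le1/L .$$

**Remark 1.5 (Uniformity in the cell).** The bound does not involve $\|A\|$, and it holds at spectral edges and atoms of $H_\infty$. We need this uniformity because our cells depend on $n$, with $k\approx\log^3n$.

**Remark 1.6 (Scope).** Theorem 1.2 treats each energy separately. We do not prove it for all $\lambda$ on a single event. Our constant $C$ is very large, whereas the predicted size of the remainder is $\sqrt{\log n}$.

### 1.2 Prior Work

**Random surfaces.** Monk [Mon22] proved a Weyl law with a logarithmic saving in the Weil–Petersson model. Kim and Tao [KT26] obtained the remainder $n^{1-\alpha}$, simultaneously at all energies, for random degree-$n$ covers of a closed surface. They also gave a criterion for other models, which yields some $\alpha<1/12$. For random Belyi surfaces, Shen and Wu [SW25] proved a nearly optimal spectral gap, but we know of no earlier power saving in Problem 1.1. Rudnick [Rud23] and Naud [Nau22] found the GOE variance for smooth statistics in the other two models, taking the large volume limit before shrinking the window.

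**Random graphs.** Local laws for random regular graphs of fixed degree were proved in [BHY19, HY24], and optimal rigidity in [HMY24]. Huang and Xu [HX26] proved a local law for random lifts of a fixed graph, away from singular energies. These proofs rest on the stability of a self-consistent equation. Ours uses no stability estimate.

**Techniques.** We terminate unmatched half-edges with infinite trees, as in [BHY19]. Our normalization is a form of the balanced polar decomposition of [AEK19]. Following a resolvent along a martingale flow goes back, for Wigner matrices, to work such as [vSW19]. On the geometric side we use partition-of-unity finite elements [MB96], the peeling exploration [BCP21], and Brooks's comparison of metrics [Bro99].

## 2 Technical Overview

### 2.1 Eigenvalue Counts and Phases

We first replace $\Delta-\lambda$ by a form $H_M$. Its index can be read off from the phases of four determinants $\det(H_M-z\Gamma)$, where $\Gamma>0$ is a small *absorber*. Dividing such a determinant by its value on the tree leaves a non-backtracking determinant $D(M)$. The goal is to show that $\arg D(M)$ is polylogarithmic.

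**Exposure.** We reveal $M$ one pair at a time and follow the scattering matrix $R$ of the $m$ unmatched half-edges. If the diagonal blocks of $R$ have mean square about $1/m$, then each step changes $\arg D$ with mean and variance about $1/m$. These contributions sum to a logarithm. Flux conservation bounds the growth of the diagonal blocks, with a constant that is exactly critical.

**Weak coordinates.** Flux conservation says nothing about coordinates whose flux $w_j$ is below $m^{-1/2}$, and an accurate discretization can have many of these. We choose $\Gamma$ variationally, so that a coordinate is absorbed at a rate at least inversely proportional to its flux. The total cost is only polylogarithmic. Yet each weak coordinate dies out before we lose control of it.

**Truncation.** A few pairs are nearly resonant and would spoil the second moment estimates. We forbid them. This changes $M$ by polylogarithmically many switchings, which barely moves the phase.

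### 2.2 Preliminaries

**Linear algebra.** Put $\operatorname{Im}X=(X-X^*)/2i$. If $\operatorname{Im}X<0$, then $\operatorname{Arg}\det X$ denotes the sum of the arguments in $(-\pi,0)$ of the eigenvalues of $X$. It is continuous and invariant under congruence. If $H$ is Hermitian and invertible and $K=BH^{-1}B^*$, then Schur complementation gives
$$\begin{aligned}\operatorname{ind}(H-B^*B)-\operatorname{ind}H&=\#\{\text{eigenvalues of }K\text{ that are}>1\},\\ \operatorname{ind}H-\operatorname{ind}(H+B^*B)&=\#\{\text{eigenvalues of }K\text{ that are}\le-1\}.\end{aligned}\tag{2.1}$$

**Dimensions.** The group $\mathrm{PSL}_2(\mathbb Z)$ acts on the Farey tessellation of $\mathbb H^2$ and on its dual tree. For invariant operators, $\operatorname{Tr}$ is the trace per triangle. Sylvester's law and the min–max principle hold for the associated dimension [Lüc02]. On $\mathbb H^2$, the kernel of $1_{[0,\lambda]}(\Delta)$ equals $\mu(\lambda)/\pi$ on the diagonal, and $\mu'\le1/4$.

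**Switchings and cusps.** A *switching* replaces two pairs $xy,zy'$ of $M$ by $xz,yy'$. Let $\sigma$ rotate the half-edges of each triangle. The *walk* from $x$ enters at $x$, exits at $\sigma x$, enters at $M\sigma x$, and so on. Closed walks correspond to cusps, and the length $\omega(x)$ of the closed walk is the width of the cusp.

Let $t(x,u)\le\infty$ be the first step at which the walk from $x$ exits at $u$. Put
$$j(x)=\min\{t(x,x),t(x,Mx)\},\qquad \mathcal J(M)=\sum_x1/j(x).$$
Since $j\le\omega$, the number of cusps $\kappa=\sum_x1/\omega(x)$ is at most $\mathcal J(M)$.

**Lemma 2.1.** $\mathbb E\mathcal J(M)=O(\log n)$.

*Proof.* Reveal $M$ along the walk from $x$. Send each unmatched half-edge to the first unmatched exit of its walk. This defines a permutation, which initially consists of 3-cycles. The walk exits on the edge of $x$ only if $x$ is chosen as a partner or becomes a fixed point.

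Suppose there are no fixed points. Matching $p$ with $q$ then creates one only if $p,q$ are at distance two on the same cycle. So each reveal has at most three bad outcomes, and $\Pr[j(x)\le t]=O(t/N)$. Hence $\mathbb E[1/j(x)]=O(\log N/N)$. ∎

## 3 Reduction from Eigenvalue Counting to Index Rigidity

In this section we deduce Theorem 1.2 from Theorem 1.4. Constants may depend on $\Lambda$, but powers of $\log n$ are absolute.

### 3.1 Trial spaces

Let $\operatorname{ht}(z)=\max_{\gamma\in\mathrm{PSL}_2(\mathbb Z)}\operatorname{Im}\gamma z$, a function that descends to $S^O$. Put $Y=n^{10}$. Let $0\le\zeta\le1$ be a function of $\operatorname{ht}$ with bounded gradient, equal to $1$ below height $Y$ and to $0$ above height $2Y$.

On an ideal triangle, fix a partition of unity $\phi_1,\phi_2,\phi_3$ that is permuted by rotations. We take $\phi_i=1$ on side $i$ and $|\nabla\phi_i|=O(\operatorname{ht})$. Let $\mathcal Q$ be the union of two adjacent triangles, and let $\iota$ be its half-turn.

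Given a finite-dimensional $\iota$-invariant space $\mathcal P$ of smooth functions on $\mathcal Q$, assign $p_x\in\mathcal P$ to each half-edge, with $p_y=p_x\circ\iota$ for $xy\in M$. Then $\zeta\sum_x\phi_xp_x$ is a Lipschitz *trial function*. These functions form a space $\mathcal V_M$. On $\mathbb H^2$ we make the same definition with square-summable coefficients.

**Lemma 3.1 (Approximation).** There is such a space $\mathcal P$, of dimension $O(\log^3n)$, with the following property. Let $u$ lie in the spectral subspace $[0,\Lambda+1]$ of the Laplacian on $\mathbb H^2$, or of the Neumann Laplacian on $S^O\cap\{\operatorname{ht}\le100Y\}$. Then some trial function $v$ satisfies $\|\zeta u-v\|_{H^1}\le n^{-100}\|u\|$. Its coefficients depend linearly, boundedly and equivariantly on $u$.

*Proof.* The function $\cosh(t\sqrt\Delta)u$ is harmonic on the product with $(-1,1)$, and it has norm $O(\|u\|)$. We apply interior analytic regularity on balls of a fixed small radius in $\mathbb H^2$. On such a ball, the lift of $u$ differs in $C^1$ from its Taylor polynomial of degree $p$ by $O(2^{-p})$ times the local $L^2$ norm of this extension.

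Cover $\mathcal Q\cap\{\operatorname{ht}\le2Y\}$ symmetrically by $O(\log n)$ such balls, with a smooth partition of unity $\psi_i$. Let $\mathcal P$ be spanned by the $\psi_i$ times polynomials of degree at most $p$, and let $p_x$ be the patched Taylor polynomials. All gradients of cutoffs and all overlap multiplicities are $n^{O(1)}$. So $p=O(\log n)$ suffices. ∎

For a potential $V$, let $I(\lambda,V)$ be the index on $\mathcal V_M$ of
$$Q_{\lambda,V}(v)=\int|\nabla v|^2+(V-\lambda)v^2 .$$

**Lemma 3.2.** Let $0\le\lambda\le\Lambda+1$. Let $V$ be $\mathrm{PSL}_2(\mathbb Z)$-invariant, with $|V|\le n^{20}$ and with $L^1$ norm $\|V\|_1$ on a triangle. With probability at least $1-(\log n)^{-5}$,
$$|I(\lambda,V)-n\mu(\lambda)|\le(\log n)^{O(1)}+O(n\|V\|_1\log n).$$

*Proof.* Split $p_x=p_x^++p_x^-$ into $\iota$-even and $\iota$-odd parts. The odd parts satisfy $p_x^-=-p_y^-$. We impose $p_x^+=p_y^+$ through multipliers $g_x=-g_y$, adding $2\langle g_x,p_x^+\rangle$ to the form. This produces a cell with $f_x=(p_x^-,g_x)$ and $k=\dim\mathcal P$. It raises the index by exactly the number of multipliers, both for $M$ and on the tree.

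By Theorem 1.4, it now suffices to show that the index per triangle $\nu$ of the trial form on $\mathbb H^2$ equals $\mu(\lambda)+O(1/n+\|V\|_1\log n)$.

*Upper bound.* On the subspace $\Delta\ge\lambda+1/n$, put $B=\Delta-\lambda$ and $E=1_{B\le2n^{20}}$. There $V_-\le2EV_-E+B(1-E)$ as forms. Moreover $2EV_-E\le BE$ on a subspace of codimension at most $2\operatorname{Tr}(V_-B^{-1}E)=O(\|V\|_1\log n)$. On that subspace $Q_{\lambda,V}\ge0$, and min–max gives the bound.

*Lower bound.* Let $E$ project onto $\Delta\le\lambda-2/n$. By the same trace bound, $V_+\le\lambda-1/n-\Delta$ on a subspace of $\operatorname{ran}E$ of codimension $O(\|V\|_1\log n)$. The form $\int_{\operatorname{ht}>Y}(u^2+|\nabla u|^2)$ on $\operatorname{ran}E$ has trace $O(1/Y)$. It is therefore at most $n^{-5}\|u\|^2$ in codimension $O(n^{-5})$. On the intersection of these subspaces, the function $v$ of Lemma 3.1 has $Q_{\lambda,V}(v)\le-\|u\|^2/2n$. ∎

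### 3.2 The cusped surface and the upper bound for $S^C$

Let $\mathcal N^{\rm Neu}$ be the Neumann counting function of $S^O\cap\{\operatorname{ht}\le100Y\}$. We claim that
$$\mathcal N^{\rm Neu}(\lambda)\le I(\lambda+1/n,0)+O(\kappa\log^2n).\tag{3.1}$$
Take $u$ in the spectral subspace $[0,\lambda]$. Cusps have width at most $N\ll Y$, so the zone $Y\le\operatorname{ht}\le2Y$ of each cusp is covered by $O(1)$ small balls. Require the Taylor polynomials of $u$ on these balls to vanish. Then $u$ has $H^1$ norm at most $n^{-100}\|u\|$ on the zones.

Require also that $(1-\zeta)u$ be orthogonal to the $O(\kappa)$ Neumann eigenfunctions of $\{Y\le\operatorname{ht}\le100Y\}$ with eigenvalue at most $\Lambda+1$. Under these $O(\kappa\log^2n)$ conditions, $Q_{\lambda+1/n,0}(\zeta u)\le-\|u\|^2/2n$. Lemma 3.1 now gives (3.1).

Let $\mathcal N^\flat$ count the eigenvalues of the pseudo-Laplacian, whose form domain consists of functions with constant terms vanishing above height $100Y$. Nonconstant Fourier modes have very high energy there, so
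$$I(\lambda,0)\le\mathcal N^\flat(\lambda)\le\mathcal N^{\rm Neu}(\lambda).$$

We use the classical description of this spectrum [LP76, CdV83]. Let $\Phi$ be the scattering matrix, and let $y$ be the diagonal matrix with entries $100Y/(\text{cusp width})$. Apart from cusp forms, the multiplicity of $\frac14+t^2$, for $t>0$, is that of the eigenvalue $-1$ of the unitary matrix $y^{-it}\Phi(\frac12+it)y^{-it}$. By the Maass–Selberg relation, the eigenvalues of this matrix rotate clockwise. Each therefore passes $-1$ once per turn.

Below $\frac14$, the counts for the Laplacian and the pseudo-Laplacian differ by $O(\kappa)$, because $\kappa$ linear conditions decouple the constant terms. Hence $\mathcal N^\flat=\mathcal N^O+O(\kappa\log n)$. Together with (3.1) and Lemmas 2.1 and 3.2, this proves Theorem 1.2 for $\mathcal N^O$.

Now cut $S^C$ at height $100Y$ and impose Neumann conditions. The Dirichlet energy is conformally invariant, and the Schwarz lemma gives $dA_C\le dA_O$. The same lemma bounds $dA_C$ on each cap by the area form of a hyperbolic disc of radius $o(1)$. So each cap contributes one eigenvalue below $\Lambda$. Thus $\mathcal N^C\le\mathcal N^{\rm Neu}+\kappa$, which gives the upper bound for $\mathcal N^C$.

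### 3.3 The lower bound for $S^C$

Put $V=1-dA_C/dA_O\in[0,1]$. By min–max, $\mathcal N^C(\lambda)\ge I(\lambda,\lambda V)$. The potential $V$ depends on $M$, so Lemma 3.2 does not apply to it directly.

For an edge $e$ of the triangulation, put $P_e(z)=\mathbb E_ze^{-T_e}$. Here $T_e$ is the hitting time of $e$ for the diffusion on $S^O$ generated by $-\Delta$.

**Lemma 3.3.** For every $M$ we have $\sum_eP_e=O(\operatorname{ht})$. With high probability, $V\le C\sum_FP_{e_F}$ for every choice of one edge $e_F$ ending in each cusp $F$.

*Proof.* If $d$ is the distance to a geodesic in $\mathbb H^2$, then $(\Delta+1)\cosh^{-3/2}d\ge0$. So $\sum_eP_e(z)$ is at most the sum of $\cosh^{-3/2}d$ over all Farey edges.

Farey edges correspond to bases $u,v$ of the unimodular lattice $(\mathbb Z+z\mathbb Z)/\sqrt{\operatorname{Im}z}$, and $\cosh d=|u||v|$. Given the shorter vector $u$, there are $O(X/|u|^2)$ choices of $v$ with $|u||v|\le X$. The shortest vector of the lattice has $|u|^{-2}=\operatorname{ht}(z)$. The other primitive vectors have length bounded below, and $O(\rho^2)$ of them have length at most $\rho$. So $O(X(\operatorname{ht}+\log X))$ edges have $\cosh d\le X$, and the first claim follows.

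Write $dA_C=e^{-2f}dA_O$, so that $f\ge0$ and $\Delta f+1-e^{-2f}=0$. For each fixed $\ell_0$, with high probability the cusps have disjoint embedded horocycles of length $\ell_0$ [BM04]. For $\ell_0$ large, Brooks's theorem [Bro99] then gives $f\le1/2$ outside cusp neighbourhoods whose boundaries have length at most a constant $\ell$.

Outside these neighbourhoods $(\Delta+1)f\le0$. So $f(z)\le\frac12\mathbb E_ze^{-T}$, where $T$ is their hitting time. Every point in the neighbourhood of $F$ is within distance $\ell$ of $e_F$, so $P_{e_F}\ge c(\ell)>0$ there. The strong Markov property and $V\le\min(1,2f)$ finish the proof. ∎

We may assume $\lambda>1/4$. Decrease $\lambda$ by less than $1/n$ so that $Q_{\lambda,0}$ is nondegenerate on every $\mathcal V_M$, and on every subspace obtained by setting the coefficients of two edges to zero.

**Step 1: an invariant reference potential.** Put $\Upsilon=n^{-1}\operatorname{ht}\cdot1_{\operatorname{ht}\le2Y}$, so that $\|\Upsilon\|_1=O(\log n/n)$. Let $H$ represent $Q_{\lambda,0}$ on $\mathcal V_M$. Let $B$ be multiplication by $\Upsilon^{1/2}$, mapping $\mathcal V_M$ into the $L^2$ space of the disjoint triangles. Put $K=BH^{-1}B^*$.

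Apply Lemma 3.2 to the potentials $0$ and $\pm s\Upsilon$ for all powers of two $1\le s\le n^2$. By (2.1), on an event $\mathcal E$ of probability $1-o(1)$, the operator $K$ has at most $sL_1$ eigenvalues of modulus above $1/s$ for each such $s$. Here $L_1=(\log n)^{O(1)}$. Define
$$h=\sum_s\frac{sK^2}{1+s^2K^2},\qquad \mathfrak t(W)=\operatorname{tr}\min(1,h^{1/2}Wh^{1/2})\quad(W\ge0).$$
Then $0\le h\le2$. On $\mathcal E$ we have $\operatorname{tr}h=O(L_1\log n)$, and $-K\le3h+2n^{-2}$ up to a term of rank at most $L_1$.

The functional $\mathfrak t$ is monotone, and it is subadditive by Rotfel'd's trace inequality. On $\{\operatorname{ht}\le2Y\}$ put $W=\lambda V/\Upsilon=O(n)$ and $W_e=P_e/\Upsilon$. Let $e(x)$ be the edge containing $x$. By (2.1) and Lemma 3.3, choosing the best edge in each cusp, with high probability
$$I(\lambda,0)-I(\lambda,\lambda V)\le L_1+6\,\mathfrak t(W)\le L_1+C\sum_x\frac{\mathfrak t(W_{e(x)})}{\omega(x)} .\tag{3.2}$$

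**Step 2: averaging over switchings.** Let $y=Mx$. Choose $z\notin\{x,y\}$ uniformly and let $y'=Mz$. Let $\tilde M$ be the switched matching containing $xz$ and $yy'$, and mark its quantities with a tilde. The map $(M,x,z)\mapsto(\tilde M,x,y)$ is a bijection.

The two surfaces are isometric once they are cut along the switched edges. Hence $W_{e(x)}\le\tilde W_{\tilde e(x)}+\tilde W_{\tilde e(y)}$. The two trial spaces share a subspace of codimension $O(k)$, so $h-\tilde h$ has rank $O(k\log n)$. On $\mathcal E$ it follows that, for some $L_2=(\log n)^{O(1)}$,
$$\operatorname{tr}\tilde h\le L_2,\qquad \mathfrak t(W_{e(x)})\le L_2+\operatorname{tr}\tilde h\tilde W_{\tilde e(x)}+\operatorname{tr}\tilde h\tilde W_{\tilde e(y)} .$$

The closed $M$-walk from $x$ ends by exiting at $y$. It agrees with an $\tilde M$-walk between visits to the switched edges. Its first and last such segments give, respectively,
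$$\frac1{\omega(x)}\le\frac1{\tilde j(x)}+\frac1{\tilde t(x,y)}+\frac1{\tilde t(x,y')},\qquad \frac1{\omega(x)}\le\frac1{\tilde j(y)}+\frac1{\tilde j(y')}+\frac1{\tilde t(x,y)}+\frac1{\tilde t(z,y)} .$$
With either argument fixed, $\tilde t$ takes each finite value at most once. So for given $\tilde M$, the weight $1/\omega(x)$ sums to $O(\mathcal J(\tilde M)+\log n)$ over $x$ for each $y$, and also over $y$ for each $x$.

By Lemma 3.3, $\sum_x\operatorname{tr}\tilde h\tilde W_{\tilde e(x)}=O(n\operatorname{tr}\tilde h)$. Lemma 2.1 now shows that the sum in (3.2), restricted to $\mathcal E$, has expectation $O(L_2\log n)$. Markov's inequality and Lemma 3.2 complete the proof of Theorem 1.2. ∎

## 4 Reduction from Index Rigidity to a Phase Estimate

From now on, matrices of size $k$ act on each half-edge separately. Scalar $N\times N$ matrices, such as the permutation matrix of $M$, act on the half-edge index.

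### 4.1 Input: the phase of a non-backtracking determinant

**Definition 4.1.** A *scatterer with margin $a>0$* is a complex symmetric, block circulant matrix $R_\circ$ on $(\mathbb C^k)^3$ with zero diagonal blocks, together with real diagonal $k\times k$ matrices $0<w\le1$ and $-1\le c\le1$. We require that for all $p$ and $b=R_\circ p$,
$$b^*wb+a\,(p-b)^*w^{-1}(p-b)\le p^*wp+\operatorname{Im}p^*cb .\tag{4.1}$$
With $R_0=R_\circ^{\oplus n}$, we also require that $D(\Pi)=\det(1-\Pi R_0)$ be nonzero for every real symmetric $N\times N$ contraction $\Pi$.

These contractions form a convex set, so there is a continuous branch of $\arg D$ with $\arg D(0)=0$. Along a segment, $D$ is a zero-free polynomial. Hence
$$|\arg D(\Pi)-\arg D(\Pi')|\le\pi k\operatorname{rank}(\Pi-\Pi').\tag{4.2}$$

**Proposition 4.2 (Proved in Section 5).** There is an absolute constant $C_0$ such that the following holds. If $L\ge(2k\log N)^{C_0}$ and $N\ge L^{10^5}$, then every scatterer with margin $a\ge L^{10^4}/N$ satisfies
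$$\Pr\big[\,|\arg D(M)|>L^{10^5+1}\,\big]\le L^{-1/2}.$$

### 4.2 Choice of the absorber

Adding a small positive multiple of the identity to $A$ does not change any $\operatorname{ind}H_M$, and it changes $\nu(A)$ arbitrarily little. So we may assume that $H_\infty$ is injective and that the $\mathbb R^{k'}$ block of $A$ is invertible. After a Schur complement, we may also assume $k'=0$. Then $H_M$ and $H=H_\infty$ have one variable in $\mathbb R^k$ per edge.

For a real $k\times k$ matrix $\Gamma>0$ and $\operatorname{Im}z>0$, let $G(z)$ be the diagonal block of $(H-z\Gamma)^{-1}$ at an edge. It is complex symmetric, and $\operatorname{Im}G(z)>0$.

**Lemma 4.3.** For $0<a<1/(4k)$ there is $\Gamma$ with $\Gamma\ge a(\operatorname{Im}G(i))^{-1}$ and $\operatorname{tr}\Gamma\operatorname{Im}G(i)=3ak$.

*Proof.* Let $\mathcal U(\Gamma)$ be the real part of the trace per edge of $\log(H-i\Gamma)$. Its gradient is $\operatorname{Im}G(i)$, so $\mathcal U$ is increasing. Consider
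$$\Psi(\eta,\Gamma_1)=\mathcal U(\eta+\Gamma_1)-a\log\det\Gamma_1-2ak\log\eta,\qquad\eta>0,\ \Gamma_1>0 .$$
At a critical point, $\operatorname{Im}G(i)=a\Gamma_1^{-1}$ and $\eta\operatorname{tr}\operatorname{Im}G(i)=2ak$. So $\Gamma=\eta+\Gamma_1$ works, and it suffices to show that $\Psi$ attains its minimum.

Let $v$ be a unit vector on one edge, and let $\psi=(H-i\Gamma)^{-1}v$ with $\Gamma\ge\eta$. Then
$$v^*\operatorname{Im}G(i)v=\|\Gamma^{1/2}\psi\|^2\ge\big(2\|H\|^2/\eta+2\|\Gamma\|\big)^{-1}.$$
Put $g=\|\Gamma_1\|$ and $s=g\eta/(\|H\|^2+\eta^2)$. Integrating in the direction of the top eigenvector of $\Gamma_1$ gives $\mathcal U(\eta+\Gamma_1)\ge\mathcal U(\eta)+\frac12\log(1+s)$. Therefore
$$\Psi\ge\big[\mathcal U(\eta)-ak\log(\|H\|^2\eta+\eta^3)\big]+\big[\tfrac12\log(1+s)-ak\log s\big]+a\log\frac{g^k}{\det\Gamma_1}.$$
Since $H$ is injective, $\mathcal U(\eta)=o(\log(1/\eta))$ as $\eta\to0$. Also $\mathcal U(\eta)\ge k\log\eta$. So each bracket tends to $+\infty$ at both ends of its range. The last term is nonnegative and controls the condition number of $\Gamma_1$. Hence $\Psi$ has compact sublevel sets. ∎

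### 4.3 Proof of Theorem 1.4

Replacing $L$ by a fixed power of itself, we may assume $L\ge(2k\log N)^{C_0}$ and aim for failure probability $4L^{-1/2}$. If $N<L^{10^5}$, the theorem is trivial. Otherwise put $a=L^{10^4}/N$, and take $\Gamma$ from Lemma 4.3 with parameter $12a$.

Fix $z\in\{i,2i,1+i,-1+i\}$. The spectral theorem gives $\operatorname{Im}G(z)\ge\frac13\operatorname{Im}G(i)$.

**Normal form.** By a real change of basis in $\mathbb R^k$, we can make $G(z)$ a diagonal unitary matrix $U$. Put
$$w=\tfrac12\operatorname{Im}U,\qquad c=-\operatorname{Re}U,\qquad\Omega=\tfrac12U^{-1},\qquad A_z=A-\tfrac z2\Gamma .$$
Then $-\operatorname{Im}\Omega=w$ and $-\operatorname{Im}A_z\ge aw^{-1}$.

The two half-trees at an edge are isomorphic, so each has Schur complement $\Omega$. Hence $(A_z+\Omega)^{-1}$ is the block of the tree resolvent at a vertex, and its diagonal blocks equal $U$. Thus
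$$R_\circ=1-U^{-1/2}(A_z+\Omega)^{-1}U^{-1/2}$$
is symmetric and block circulant, with zero diagonal blocks.

For $b=R_\circ p$, the vector $f=U^{1/2}(p-b)$ solves $(A_z+\Omega)f=U^{-1/2}p$. So $\operatorname{Im}p^*U(p-b)=f^*(w-\operatorname{Im}A_z)f$, and expanding gives (4.1). Moreover
$$D(\Pi)=\det\big((1+\Pi)\Omega+(1-\Pi)A_z\big)\big/\det(A_z+\Omega).$$
A null vector $f$ of the numerator has no component in $\ker(1-\Pi)$. Pairing the equation with $(1-\Pi)^{-1}f$ and taking imaginary parts gives $f=0$. So $R_\circ$ is a scatterer with margin $a$.

**The phase.** For $0\le s<1$,
$$\arg D(sM)=\operatorname{Arg}\det\Big(A_z+\frac{1+sM}{1-sM}\Omega\Big)-\operatorname{Arg}\det(A_z+\Omega).$$
Rescale $\ker(1-M)$ by $\sqrt{1-s}$ and let $s\uparrow1$. The first matrix becomes block diagonal. It equals $2\Omega$ on $\ker(1-M)$, and it is congruent to $H_M-z\Gamma$ on $\ker(1+M)$.

Let $\lambda_j$ be the eigenvalues of $\Gamma^{-1/2}H_M\Gamma^{-1/2}$, and put $\theta_z(\lambda)=-\frac1\pi\arg(\lambda-z)$. We have shown that
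$$\sum_j\theta_z(\lambda_j)=n\beta_z-\tfrac1\pi\arg D(M),\tag{4.3}$$
where $\beta_z$ depends only on $A$, $\Gamma$ and $z$.

To identify $\beta_z$, keep $A$ and $\Gamma$ fixed and let the number of triangles tend to infinity. Proposition 4.2 and local convergence to the tree give $\beta_z=\int\theta_z\,d\varrho$. Here $\varrho$ is the spectral measure per vertex of $\Gamma^{-1/2}H\Gamma^{-1/2}$.

**Removing the smoothing.** For all real $\lambda$,
$$|1_{\lambda<0}-2\theta_i+\theta_{2i}|\le C(\theta_{1+i}-\theta_{-1+i})\le\frac{C'}{1+\lambda^2}.$$
Also $\varrho(-\infty,0)=\nu(A)$, and
$$\int\frac{d\varrho}{1+\lambda^2}=\tfrac32\operatorname{tr}\Gamma\operatorname{Im}G(i)=O(ak).$$
Apply (4.3) and Proposition 4.2 at the four values of $z$. This gives $|\operatorname{ind}H_M-n\nu(A)|=O(L^{10^5+1}+nak)$ with probability at least $1-4L^{-1/2}$. ∎

## 5 Proof of the Phase Estimate

**Asymptotic conventions.** In this section, $\lesssim$ and $O(\cdot)$ hide factors $C(k\log N)^C$ with $C$ absolute. We choose $C_0$ last, so that these factors are below $L^{1/10}$. In particular $\sum_{m\le N}1/m\lesssim1$. We write $|\cdot|$ for the Hilbert–Schmidt norm of a matrix or of a family of blocks, $\|\cdot\|$ for the operator norm, and $\|\cdot\|_p$ for Schatten norms.

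**Section outline.** Sections 5.1 and 5.2 define a truncated exposure process and three regularity conditions. Section 5.3 shows that weak coordinates die out. Section 5.4 shows that the three conditions persist, and Section 5.5 bounds the phase.

### 5.1 Regular states

A *state* is a partial matching $M_*$ with $m$ unmatched half-edges. Unless stated otherwise, the indices $e,f,x,y$ range over the unmatched ones, and $\mathbf 1$ is their indicator vector. Put
$$\Pi=M_*+\tfrac1m\mathbf 1\mathbf 1^T,\qquad P=1-\Pi^2,\qquad\mathcal G=(1-R_0\Pi)^{-1}R_0P,\qquad R=P\mathcal G .$$
Thus $P$ projects onto mean-zero vectors on the unmatched half-edges. The matrix $R$ is complex symmetric, and its block rows and columns sum to zero.

Apply (4.1) to the input $p+\Pi\mathcal Gp$ with $p=Pp$, whose output is $\mathcal Gp$. Writing $\mathcal G_u$ for block rows, we obtain
$$R^*wR+a\sum_{uv\in M_*}(\mathcal G_u-\mathcal G_v)^*w^{-1}(\mathcal G_u-\mathcal G_v)\le wP+\operatorname{Im}(cR).\tag{5.1}$$

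Define
$$\delta_e=R_{ee},\quad S=\sum_e\delta_e,\quad\bar\delta=\frac Sm,\quad r^2=\sum_e|\delta_e|^2,\quad q=\frac{r^2}m,\quad F_{ef}=|R_{ef}|^2,\quad C_e=\sum_fF_{ef}.$$
The diagonal blocks of (5.1) and of its complex conjugate give
$$\sum_fR_{fe}^*wR_{fe}\le w+|\delta_e|,\qquad\sum_fR_{ef}wR_{ef}^*\le w+|\delta_e| .\tag{5.2}$$
The averages over $e$ of the left sides are at most $w+|\bar\delta|$.

Set
$$(\varepsilon_0,\varepsilon_1,\varepsilon_2,\varepsilon_3)=(L^{10},L^{100},L^{200},L^{1000})/\sqrt m .$$
Let $\chi_i$ project onto the coordinates $j\le k$ with $w_j\le\varepsilon_i$. Call $j$ *weak* if $w_j\le\varepsilon_1$. With $E_{jj}$ the projection onto coordinate $j$, put
$$V_j=\frac1m\sum_e|(RE_{jj}R^*)_{ee}|^2,\qquad d=\frac1m|R\chi_2|^2 .$$
A state is *regular* if

- **(R1)** $r^2\le L^{10}$;
- **(R2)** $|\bar\delta|\le L^3/\sqrt m$;
- **(R3)** $V_j\le L^{-99}$ for every weak $j$.

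Testing (4.1) on basis vectors shows that $w_j^2\ge a$ and, by symmetry, that the entries of $R_\circ$ have modulus at most $1$. So $\chi_2=0$ while $m>N/2$. In the empty state $R=R_0P$, whence $|\delta_e|\lesssim1/N$. The empty state is therefore regular.

Below we always have $m\ge m_0:=L^{10^5}$.

**Lemma 5.1.** In a regular state the following hold.

(a) $\sum_eC_e^2\lesssim m$. In particular $|R|^2\lesssim m$, $d\lesssim1$, and $V_j\lesssim1$ for all $j$.

(b) $\|F\|^2\lesssim L^{-99}m$.

(c) For every $k\times k$ matrix $X$, we have $\frac1m\sum_{e,x}|R_{ex}XR_{xe}|^2\le(1+O(1/L))|X|^2$. The same holds with $R_{ex}^*$ in place of $R_{xe}$.

(d) If $\varepsilon_1<w_j\le\varepsilon_2$, then $\frac1m\sum_{e,x}|R_{ex}E_{jj}|^4\lesssim d+L^{-190}$.

*Proof.* (a) Put $C_e^{ij}=\sum_f|R^{ij}_{ef}|^2$. By (5.2),
$$C_e^{ij}\le\frac{w_i+|\delta_e|}{w_j},\qquad\sum_eC_e^{ij}\le\frac{m(w_j+|\bar\delta|)}{w_i}.$$
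If $j$ is not weak, we split according to whether $|\delta_e|\le w_i$. This gives $\sum_e(C_e^{ij})^2\le4m+4r^2/\varepsilon_1^2\lesssim m$. If $j$ is weak, we use (R3).

For the remaining parts put $s_e=|\delta_e|/\varepsilon_1$, so that $\sum_es_e^2\le L^{-190}m$. Write $R=R^{\rm g}+R^{\rm b}$, where $R^{\rm g}$ keeps the entries $R^{ij}_{ef}$ with $i,j$ not weak and $s_e,s_f\le1/L$.

For $i,j$ not weak, (5.2) gives $C_e^{ij}\le(1+s_e)w_i/w_j$ and $|R_{ef}^{ij}|^2\le(1+s_f)w_j/w_i$. So the entries of $R^{\rm g}$ have modulus at most $2$, and
$$\sum_{f:\,s_f\le s_e}|R^{ij}_{ef}|^4\le(1+s_e)^2 .$$
Summing over $e$ with $s_e>1/L$, and using (R3) for the weak coordinates, gives
$$\sum_{e,f}|R^{\rm b}_{ef}|^4\lesssim L^{-99}m .\tag{5.3}$$

(b) The part of $F$ coming from $R^{\rm b}$ is bounded by (5.3). In the part coming from $R^{\rm g}$, the rows and columns with $C_e>m^{1/3}$ have squared Hilbert–Schmidt norm $\lesssim m^{2/3}$, by (a). What remains has norm at most $m^{1/3}$, by the Schur test.

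(c) Fix $x$ and consider the map $X\mapsto(R^{\rm g}_{ex}XR^{\rm g}_{xe})_e$. Measure all blocks in the norm $|w^{1/2}\cdot w^{-1/2}|$. The first inequality in (5.2), used at $x$ for the left factor and at $e$ for the right factor, bounds the norm of this map by $1+1/L$. The second inequality does the same for the norm $|w^{-1/2}\cdot w^{1/2}|$. Interpolation between weighted $\ell^2$ spaces gives the same bound without weights.

By (5.3) and Hölder's inequality, restoring $R^{\rm b}$ adds $O(L^{-24})|X|^2$ to the average. Since $R_{ex}^*=\overline{R_{xe}}$, the second version has the same proof.

(d) Entries of modulus at most $2$ contribute $O(d)$. For the others, symmetry lets us assume that the column coordinate has the larger weight, which exceeds $\varepsilon_1$. The squares in row $e$ then sum to at most $1+s_e$. So these entries occur only where $s_e>3$, and they contribute $O(\frac1m\sum_es_e^2)$. ∎

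### 5.2 The truncated process

Match $x$ with $y$, and mark the new state with a prime. Let $\mathbf e_x$ be the standard basis vector, and put
$$E=(P\mathbf e_x,P\mathbf e_y),\qquad J_0=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad J=J_0+\frac1{m-2}\begin{pmatrix}1&1\\1&1\end{pmatrix}.$$
Direct computation gives $\Pi'=\Pi+EJE^T$. The columns of $E$ span the range of $P-P'$, and for $e\ne x,y$,
$$P'\mathbf e_e=P\mathbf e_e+\frac{P\mathbf e_x+P\mathbf e_y}{m-2}.$$
Put $B=E^TRE$ and $T=(J^{-1}-B)^{-1}$. The Woodbury identity gives
$$\frac{D(\Pi')}{D(\Pi)}=\det(1-BJ),\qquad R'=P'XP',\qquad X=R+RETE^TR,\qquad E^TX=J^{-1}TE^TR .\tag{5.4}$$

Define
$$\vartheta=|R_{xy}|+|\delta_x||\delta_y|+1_{x=y},\qquad\tau=(1+|\delta_x|+|\delta_y|)^2/m .$$
Call $(x,y)$ *admissible* if $\vartheta\le1/L$. The *truncated process* starts from the empty state and repeatedly matches a uniformly random admissible pair. It *stops* when the state is irregular or $m\le m_0$, and the matching is then completed uniformly. The symbol $\sum_t$ denotes a sum over the steps taken before stopping.

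In one-step estimates, $\mathbb E$ is the expectation over the next admissible pair. We write $\mathbb E_0$ for the expectation over independent uniform $x,y$, and $[f]=(\mathbb E_0|f|^2)^{1/2}$.

**Lemma 5.2.** In a regular state, $[\vartheta]\lesssim m^{-1/2}$, $[\tau]\lesssim1/m$ and $\tau\lesssim L^{10}/m$. A uniform pair is inadmissible with probability $O(L^2/m)$. Given $x$, it is inadmissible with probability $O(L^2m^{-1/2})$. For every function $f$ of the pair,
$$|\mathbb Ef-\mathbb E_0f|+\mathbb E(\vartheta+\tau)|f|\lesssim Lm^{-1/2}[f].\tag{5.5}$$
For admissible pairs, and symmetrically in $x$ and $y$,
$$T_{xy}=1+O(\vartheta+\tau),\quad T_{xx}=\delta_y+O(\vartheta|\delta_y|+\tau),\quad X_{xx}=\delta_x+O(\vartheta|\delta_x|+\tau).\tag{5.6}$$

*Proof.* The moment and probability bounds follow from (R1), Lemma 5.1(a) and Chebyshev's inequality. Note that (a) gives $C_x\lesssim\sqrt m$. Then (5.5) is the Cauchy–Schwarz inequality.

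The matrix $BJ_0$ has diagonal blocks $R_{xy},R_{yx}$ and off-diagonal blocks $\delta_x,\delta_y$. In its Neumann series the off-diagonal blocks alternate. This gives the first two estimates in (5.6) for $T_0=J_0(1-BJ_0)^{-1}$. Finally, $T-T_0=O(\|T_0\|^2/m)=O(\tau)$, and $E^TXE=J^{-1}TJ^{-1}-J^{-1}$. ∎

### 5.3 Weak coordinates die out

This is where the margin is used. The matched edges absorb little in total, and the newest edge is a typical matched edge.

**Lemma 5.3.** $\mathbb E\sum_td^2/m\lesssim L^{-1000}$. Consequently $\mathbb E\sum_t\sqrt d/m\lesssim L^{-250}$.

*Proof.* Put $p=L^{-1000}$. We may restrict to $m\le N/2$. Let $\sigma_x$ be the block rows of $\chi_3R\chi_2$, and put $d_0=\mathbb E_0|\sigma_x|^2$. The averaged form of (5.2) gives $d\le d_0+O(\varepsilon_2/\varepsilon_3)$.

The rows $\sigma_x$ sum to zero, so $\mathbb E_0|\sigma_x-\sigma_y|^2=2d_0$. The fourth moment is $\lesssim1$ by Lemma 5.1(a). By Cauchy–Schwarz,
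$$d^2\lesssim p+\Pr\nolimits_0\big[|\sigma_x-\sigma_y|^2>p\big].$$

For $uv\in M_*'$ put $\phi(uv)=|\chi_3(\mathcal G'_u-\mathcal G'_v)\chi_2|^2$. By (5.4),
$$\mathcal G'_x-\mathcal G'_y=(1,-1)J^{-1}TE^TRP'.$$
So $\sqrt{\phi(xy)}$ differs from $|\sigma_x-\sigma_y|$ by
$$O\big((\vartheta+\tau+|\delta_x|+|\delta_y|)(1+\sqrt{C_x}+\sqrt{C_y})\big),$$
which has mean $O(L^5m^{-1/2})$. Hence
$$d^2\lesssim p+\Pr[\phi(xy)>p/4].\tag{5.7}$$

If $M_*'$ satisfies (R2), call a pair of $M_*'$ *heavy* when $\phi>p/4$. Otherwise call no pair heavy. This notion depends only on the set $M_*'$. When (R2) holds, taking the trace of (5.1) against $\chi_2$ gives
$$\sum_{uv}\phi(uv)\lesssim m\varepsilon_2\varepsilon_3/a\le L^{-8800}N.$$
So heavy pairs always form at most a fraction $p$ of $M_*'$.

Consider the untruncated process, and read it backwards. Given $M_*'$ and all later pairs, the last pair is uniform in $M_*'$. By Azuma's inequality, the probability that more than $pm_1$ steps with $m\in(m_1/2,m_1]$ add a heavy pair is at most $e^{-p^2m_1/10}$.

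By Lemma 5.2, the truncated process has density at most $e^{O(L^2)}$ with respect to the untruncated one. Since $m_1\ge m_0$, this event remains negligible. Now sum (5.7) over dyadic ranges of $m$. At most one step leads to a state violating (R2), and it contributes $O(1/m_0)$. The second claim follows from Hölder's inequality. ∎

### 5.4 Regularity persists

For all unmatched $e$, the diagonal blocks of $X$ are $X_{ee}=\delta_e+\beta_e+\gamma_e$, where
$$\beta_e=R_{ex}T_{xy}R_{ye}+(x\leftrightarrow y),\qquad\gamma_e=R_{ex}T_{xx}R_{xe}+(x\leftrightarrow y).$$
Let $\beta^0,\gamma^0$ be obtained by replacing the blocks of $T$ with their main terms in (5.6). Because the rows of $R$ sum to zero, $\mathbb E_0\beta^0=0$.

**Lemma 5.4.** The process stops with (R1) violated with probability $O(1/L)$.

*Proof.* For $e\neq x,y$, (5.4) gives $\delta'_e=X_{ee}+\zeta_e$, where
$$|\zeta|\lesssim\|T\|(1+\sqrt{C_x}+\sqrt{C_y})/m.$$
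Thus $\mathbb E|\zeta|^2\lesssim m^{-2}$. We expand $r'^2=\sum_{e\ne x,y}|\delta_e+\beta_e+\gamma_e+\zeta_e|^2$.

*Removal.* By Lemma 5.2, deleting $x$ and $y$ from the sum gains at least $2q(1-O(1/L))$ in expectation.

*Quadratic terms.* We have $\mathbb E|\beta|^2\lesssim m^{-2}\sum_eC_e^2\lesssim1/m$. The cross term between the two halves of $\gamma$ obeys the same bound, since $|T_{xx}||T_{yy}|\lesssim1$. By Lemma 5.1(c) and (5.6), each half of $\gamma$ has mean square at most $(1+O(1/L))q+O(1/m)$. Therefore
$$\mathbb E|\beta+\gamma+\zeta|^2\le2q(1+O(1/L))+O(L/m).$$

*Linear terms.* By the last estimate in (5.6), extending the sums $\langle\delta,\beta+\gamma\rangle$ to $e=x,y$ costs $O(q/L+1/m)$. By (5.5), $|\mathbb E\langle\delta,\beta\rangle|\lesssim Lr/m$. By (R2),
$$|\mathbb E_0\langle\delta,\gamma^0\rangle|\le\frac2m\sum_e|\delta_e|C_e|\bar\delta|\lesssim\frac{L^3r}m .$$
Each half of $\langle\delta,\gamma^0\rangle$ is dominated by a function of the form $f=|\delta_y|\sum_eF_{ex}|\delta_e|$, and $[f]\le\|F\|q$. By (5.5) and Lemma 5.1(b), passing to $\mathbb E\langle\delta,\gamma\rangle$ costs $O(q/L+r/m)$. Finally, $\zeta$ contributes $O(r/m)$.

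The terms $\pm2q$ cancel, leaving
$$\mathbb Er'^2-r^2\le O\big((r^2/L+L^3r+L)/m\big)=O(L^9/m).$$
The maximal inequality for the nonnegative process $r^2$ finishes the proof. ∎

**Lemma 5.5.** The process stops with (R2) violated with probability $O(1/L)$.

*Proof.* Put $u=w+\varepsilon_0$, and define
$$\|Z\|_u=\|u^{1/2}Zu^{1/2}\|_1,\qquad\Phi(Z)=\frac1m\sum_{e,x}R_{ex}ZR_{xe},\qquad\mathcal A=1+\frac2m(\Phi-1).$$
It suffices to keep $\|S\|_u\le L^{13}$, since $|\bar\delta|\le\|S\|_u/(m\varepsilon_0)$.

*Noise.* By (5.4),
$$S'=S+\sum_e(\beta_e+\gamma_e)-X_{xx}-X_{yy}+O(\tau).$$
With the main terms of (5.6), the right side has $\mathbb E_0$-mean $\mathcal AS$. Write $S'=\mathcal AS+\xi$.

Each entry of $u^{1/2}(\sum_e\beta_e)u^{1/2}$ has the form $\operatorname{tr}T_{xy}(RgR)_{yx}+(x\leftrightarrow y)$, where $\|u^{-1/2}gu^{-1/2}\|\le1$. By Hölder's inequality and (5.1),
$$|RgR|\le|R^*uR|\le|R^*wR|+\varepsilon_0|R|^2\lesssim\varepsilon_0m .$$
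So $[(RgR)_{yx}]\lesssim\varepsilon_0$. The other main terms are dominated by $|\delta_y|C_x+|\delta_x|$ and its mirror image, whose root mean square is $\lesssim\sqrt q\le\varepsilon_0$. By (5.5) and (5.6),
$$\mathbb E\|\xi\|_u^2\lesssim L^{20}/m,\qquad\|\mathbb E\xi\|_u\lesssim L^{11}/m .\tag{5.8}$$

*Propagation.* We have $\frac1m\sum_{e,x}R_{ex}^*R_{ex}\lesssim d+w/\varepsilon_1$, as one sees by splitting along $\chi_1$. Also $(1-\frac2m)\varepsilon_0'\le(1-\frac1m)\varepsilon_0$ and $2|\bar\delta|\le\varepsilon_0$. With the averaged form of (5.2), these facts give
$$\Big(1-\frac2m\Big)u'+\frac2{m^2}\sum_{e,x}R_{ex}^*u'R_{ex}\le\Big(1+\frac{O(d+L^{-90})}m\Big)u .$$
The complex conjugate inequality holds as well. The Cauchy–Schwarz inequality for the trace norm then yields
$$\|\mathcal AZ\|_{u'}\le\big(1+O(d+L^{-90})/m\big)\|Z\|_u .$$
In the same way, $\|\Phi Z\|_u\lesssim\|Z\|_u$. By Lemma 5.3, with probability $1-O(1/L)$ the product of the displayed factors over all steps is at most $2$.

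*Conclusion.* Let $\Xi$ be the partial sums of $\xi$, restarted at the beginning of each dyadic range of $m$. Within a range the norms $\|\cdot\|_u$ are comparable. So (5.8) and Doob's inequality give $\mathbb E\max\|\Xi\|_u\lesssim L^{11}$ for each range.

Within a range, $(S-\Xi)'=\mathcal A(S-\Xi)+(\mathcal A-1)\Xi$. On the event above it follows that, up to and including the stopping time,
$$\|S\|_u\lesssim1+\sum_{\text{ranges}}\max\|\Xi\|_u .$$
Markov's inequality finishes the proof. ∎

**Lemma 5.6.** The process stops with (R3) violated with probability $O(1/L)$.

*Proof.* Fix $j$ and consider a step with $w_j\le\varepsilon_2$. Let $\rho_e$ be the block rows of $RE_{jj}$, and put
$$\Theta_{ef}=\rho_e\rho_f^*,\qquad Z_e=\Theta_{ee},\qquad z_e=|\rho_e|^2\le C_e,\qquad V=V_j,\qquad V^\circ=\frac1m\sum_{e,x}|R_{ex}E_{jj}|^4 .$$
Then $V^\circ\le V$, $\mathbb E_0z_x\le d$, and $\sum_f|\Theta_{ef}|^2\le mdz_e$. We claim that
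$$(m-2)\,\mathbb EV'\le(m-4)V+2V^\circ+O\big(V/L+L^5\sqrt d+L^{11}m^{-1/4}\big).\tag{5.9}$$

By (5.4), row $e$ of $P'XE_{jj}$ is $\rho_e+\alpha_e$, where
$$\alpha_e=R_{ex}T_{xy}\rho_y+R_{ey}T_{yx}\rho_x+A_{ex}\rho_x+A_{ey}\rho_y,\qquad|A_{ex}|\lesssim(|\delta_y|+\tau)|R_{ex}|+L^5/m,$$
and symmetrically for $A_{ey}$. Let a superscript minus denote deletion of the columns $x$ and $y$. The projection $P'$ is dominated by this deletion, so $|Z_e'|^2\le\|\rho_e^-+\alpha_e^-\|_4^4$. Expanding and using Young's inequality,
$$|Z'_e|^2\le\|\rho_e^-\|_4^4+(1+1/L)\|\alpha_e\|_4^4+O(Lz_e|\alpha_e|^2)+4\operatorname{Re}\operatorname{tr}\big(\rho_e^-\rho_e^{-*}\rho_e^-\alpha_e^*\big).$$
We sum over $e\ne x,y$ and bound the expectation of each term.

*First term.* We have $\rho_e^-\rho_e^{-*}=Z_e-R_{ex}E_{jj}R_{ex}^*-R_{ey}E_{jj}R_{ey}^*$. Summing the squared norms over all $e$ gives $(m-4)V+2V^\circ+O(L^2m^{-1/2})$ in expectation. Each of the omitted rows $x,y$ removes at least $V-O(L^{10}m^{-1/2})$.

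*Second term.* By Lemma 5.1(c) with $X=Z_y$ or $X=Z_x$, each of the first two summands of $\alpha$ contributes at most $(1+O(1/L))V$. Their mixed term satisfies
$$\mathbb E_0\sum_eF_{ex}F_{ey}z_xz_y\lesssim\|F\|^2V/m\lesssim L^{-99}V,$$
and the other mixed terms follow from Cauchy–Schwarz. The fourth powers of the last two summands sum in expectation to $O(L^{20}\|F\|^2V/m+V/m)=O(L^{-79}V)$. By Minkowski's inequality, the total is at most $2V(1+O(1/L))$.

*Third term.* Using $\sum_ez_eC_e\lesssim m$ and $\sum_{e,x}z_eF_{ex}z_x\lesssim m\|F\|$, we get
$$\mathbb E\sum_ez_e|\alpha_e|^2\lesssim d+L^{10}m^{-1/2}.\tag{5.10}$$

*Fourth term.* Replacing $\rho^-_e$ by $\rho_e$ changes this term by $O(z_e(|R_{ex}|+|R_{ey}|)|\alpha_e|)$. By (5.10) and Cauchy–Schwarz, the total change is $O(\sqrt d+L^5m^{-1/4})$.

The first summand of $\alpha$ then gives $\sum_e\operatorname{tr}(Z_e\Theta_{ey}T_{xy}^*R_{ex}^*)$. Including $e=x$ and $e=y$ costs $O(L^5\sqrt d)$ and $O(V/L)$, respectively. With $T_{xy}=1$, the full sum has $\mathbb E_0$-mean zero. It is dominated by $f=\sum_e|Z_e||\Theta_{ey}||R_{ex}|$, and
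$$[f]^2\lesssim m\cdot m^{-2}\sum_emdz_eC_e\lesssim md .$$
So by (5.5) its expectation is $O(L\sqrt d)$. The second summand is symmetric.

For the last two summands we use
$$\sum_x|\Theta_{ex}||R_{ex}|\le\sqrt{mdz_eC_e},\qquad\sum_e|Z_e||\Theta_{ex}|\lesssim m\sqrt{dz_x}.$$
They contribute $O(L^5\sqrt d)$. This proves (5.9).

Now put $\Lambda_j=\min(\varepsilon_2/w_j,L^{100})$, and follow $\Lambda_jV_j$ from the first step with $w_j\le\varepsilon_2$. Its initial value is $\lesssim1$ by Lemma 5.1(a).

While $j$ is not weak, $\Lambda_j$ grows by a factor at most $1+\frac1{m-2}$ per step. The decay in (5.9) absorbs this growth, and Lemma 5.1(d) bounds $V^\circ$. Once $j$ is weak, $\Lambda_j=L^{100}$ is constant and we use $V^\circ\le V$. In both cases
$$\mathbb E\Lambda_j'V_j'\le\Big(1+\frac{O(1/L)}m\Big)\Lambda_jV_j+\frac{O(L^{105}\sqrt d+L^{-90})}m .$$
By Lemma 5.3 and the maximal inequality, $\Lambda_jV_j$ stays below $L$ with probability $1-O(1/L)$. For weak $j$ this is (R3). A union bound over $j$ finishes the proof. ∎

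### 5.5 Proof of Proposition 4.2

By Lemmas 5.4–5.6, the truncated process reaches $m\le m_0$ with probability $1-O(1/L)$.

For an admissible pair, conjugate $BJ$ by a scalar diagonal $2\times2$ matrix so as to balance its off-diagonal blocks. This shows that its squared spectral radius is $O(|R_{xy}|^2+|\delta_x||\delta_y|+\tau)$, which is small. By (5.4),
$$\arg D(\Pi')-\arg D(\Pi)=-2\operatorname{Im}\operatorname{tr}R_{xy}+O\big(|R_{xy}|^2+|\delta_x||\delta_y|+\tau\big).$$
The main term has $\mathbb E_0$-mean zero. By (5.5) it has mean $O(L/m)$, and its second moment is $O(1/m)$. The error term has mean $O(L^{10}/m)$. So the phase accumulated before stopping is at most $L^{11}$ with probability $1-O(1/L)$.

By (4.2), the initial phase is at most $\pi k$, and completing the last $m_0$ half-edges adds at most $\pi km_0$.

It remains to undo the truncation. Compare the process that is truncated for $t$ steps, and uniform afterwards, with the one truncated for $t+1$ steps. By Lemma 5.2, their next pairs can be coupled to agree except with probability $O(L^2/m)$. A uniform matching conditioned to contain a given pair is obtained from an unconditioned one by at most one switching. So when the pairs differ, the completions can be coupled within two switchings.

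Summing over $t$, we can couple the output of the truncated process to a uniform matching within $O(L^2)$ switchings in expectation. By (4.2), each switching changes the phase by at most $4\pi k$. Markov's inequality completes the proof. ∎
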